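\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lemmaA}{Lemma A}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\E{{\mathcal E}}
\def\N{{\mathcal N}}
\def\hw{{\widehat w}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Exact multiplicity for the interior Bernoulli problem]{Exact multiplicity of convex solutions for the interior Bernoulli problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the interior Bernoulli free boundary problem in an arbitrary bounded convex domain of $\RR^N$, $N\geq 3$. It is known that convex solutions exist precisely when the prescribed gradient $Q$ is at least a threshold $Q^*$, and that there is only one for $Q=Q^*$. We prove that for every $Q>Q^*$ there are exactly two, as in a ball: a stable one and, inside it, one of Morse index one. This answers, for convex solutions, a question that goes back to Flucher and Rumpf. The main step is to show that the second eigenvalue of the linearized problem is positive at every convex solution. For this we extend the Legendre transform of the solution to one more dimension, where the second variation becomes the integral of a quantity with a sign.
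\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^N$, $N\ge3$, be a bounded open convex set, with no regularity assumed. Given $Q>0$, the interior Bernoulli problem asks for a compact set $K\subset\Omega$ and a function $u$ such that
\begin{equation}\label{P}
\left\{\begin{array}{ll}
\Delta u=0, & \mbox{ in }\Omega\setminus K,\\[3pt]
u=0, & \mbox{ on }\partial\Omega,\\[3pt]
u=1,\quad |\nabla u|=Q,\qquad & \mbox{ on }\partial K.
\end{array}\right.
\end{equation}
The function $u$ is the capacitary potential of $K$. We extend it by $1$ in $K$ and by $0$ outside $\Omega$. We call $K$ a \emph{convex solution} if it is convex, has nonempty interior and a boundary of class $C^{2,\alpha}$, and \eqref{P} holds. Then $\partial K$ is analytic and $u$ is smooth up to $\partial K$, see \cite{KN}. The problem appears in ideal fluid flow, optimal insulation and electrochemistry; see \cite{FR} for these models.

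Solutions are the critical points of
\[
J_Q(K)=\int_\Omega|\nabla u|^2-Q^2|K|.
\]
Let $\nu$ be the outer normal to $K$ and $H$ the sum of the principal curvatures of $\partial K$. The second variation of $J_Q$ at a solution is governed by the quadratic form
\[
\E(\varphi)=\int_{\Omega\setminus K}|\nabla\varphi|^2-\int_{\partial K}H\varphi^2,
\qquad
\varphi\in\mathcal H:=\{\varphi\in H^1(\Omega\setminus K):\varphi=0\mbox{ on }\partial\Omega\}.
\]
We denote by $\mu_1(K)<\mu_2(K)\le\cdots$ the eigenvalues of the associated problem
\begin{equation}\label{lin}
\Delta\varphi=0\mbox{ in }\Omega\setminus K,\qquad
\varphi=0\mbox{ on }\partial\Omega,\qquad
-\partial_\nu\varphi-H\varphi=\mu\varphi\mbox{ on }\partial K.
\end{equation}

If $\Omega$ is a ball of radius $\varrho$, the concentric ball of radius $r$ is a solution when
\begin{equation}\label{ball}
\frac{N-2}{Q}=r\Big(1-\frac{r^{N-2}}{\varrho^{N-2}}\Big),
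\qquad\mbox{and then}\qquad \mu_1=Q-\frac{N-1}{r}.
\end{equation}
So above a critical value of $Q$ there are two radial solutions, the larger with $\mu_1>0$ and the smaller with $\mu_1<0$. In the terminology of Beurling \cite{Be}, they are elliptic and hyperbolic. The question whether a general convex domain has the same solution structure goes back to Flucher and Rumpf \cite{FR}.

The stable half of the picture is well understood. Set
\[
Q^*=\inf\{Q>0:\ \eqref{P}\mbox{ has a convex solution}\}.
\]
By the work of Henrot and Shahgholian \cite{HS} and of Cardaliaguet and Tahraoui \cite{CT}, $0<Q^*<\infty$ and there is a convex solution for every $Q\ge Q^*$. In \cite{CT} an elliptic family is constructed and the solution for $Q=Q^*$ is shown to be unique; see \cite{BS} for the $p$-Laplacian. These results rest on comparison arguments, which do not reach unstable solutions. Henrot and Onodera \cite{HO} obtained families of hyperbolic solutions from an implicit function theorem, and recalled that the picture in a general convex domain is open. A different question from \cite{FR}, on the size of $Q^*$, is treated in \cite{DjS}. As far as we know, for $N\ge3$ no upper bound for the number of convex solutions has been available.

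A similar picture appears in the paper of Molino and Rossi \cite{MR}. There a concave and a convex effect, acting in different regions, produce a threshold with two solutions on one side of it, as in \cite{ABC}. The first solution is shown to be a local minimum by using the solutions for neighbouring parameters as barriers, and the second is of mountain pass type. After a Legendre transform, \eqref{P} has a loosely analogous structure: a concave elliptic operator acts in a ball, and a destabilizing term acts on the boundary of the ball. We use the same barriers to control $\mu_1$. A mountain pass argument only bounds the number of solutions from below. To count them we prove a converse, namely that every unstable convex solution is a nondegenerate saddle of index one.

\begin{theorem}\label{Teo1}
Let $K$ be a convex solution of \eqref{P}. Then:
\begin{enumerate}
\item $\mu_2(K)>0$.
\item If $Q>Q^*$, then $\mu_1(K)\ne0$.
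\end{enumerate}
\end{theorem}

The difficulty lies in (1). The Legendre transform $w$ of $1-u$ solves the Hessian equation $\sigma_{N-1}(D^2w)=0$, and (1) becomes an inequality of Alexandrov--Fenchel type. The proofs of such inequalities in the line of Hilbert and Alexandrov (see \cite{SvH}, and \cite{GMTZ} for $k$-convex functions) would use $w$ as a positive weight, but our $w$ changes sign. We add a variable $\eta$, extend $w$ to a function $\hw(\xi,\eta)$, and use $\eta$ itself as the weight. The Hessian of $\hw$ need not lie in the G\aa rding cone of $\sigma_N$. It does lie in a larger cone, on which the second derivative of $\sigma_N$ still has only one positive direction. The analysis of $\hw$ is modelled on that of convex envelopes in \cite{ALL}, and the choice of $\hw$ was suggested by the circumscribed balls of \cite{An}.

\begin{theorem}\label{Teo2}
For every $Q>Q^*$, problem \eqref{P} has exactly two convex solutions $K_Q^-$ and $K_Q^+$. They depend continuously on $Q$ and satisfy
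\[
K_Q^-\subset\inte K_Q^+,\qquad \mu_1(K_Q^+)>0,\qquad \mu_1(K_Q^-)<0<\mu_2(K_Q^-).
\]
\end{theorem}

Together with \cite{CT}, this shows that there are $0$, $1$ or $2$ convex solutions according as $Q<Q^*$, $Q=Q^*$ or $Q>Q^*$. We deduce Theorem \ref{Teo2} from Theorem \ref{Teo1} by deforming $\Omega$ into a ball. An index bound followed by a deformation was used by Meeks and White \cite{MW} to count the minimal annuli bounded by two convex curves.

We stress that only convex solutions are counted. We do not claim that every solution of \eqref{P} is convex, nor that the sets $K^-_Q$ are nested.

\medskip

Section \ref{sect-prelim} describes the Legendre transform. Theorem \ref{Teo1} is proved in Section \ref{sect-nondeg} and Theorem \ref{Teo2} in Section \ref{sect-multi}. The Appendix contains the algebraic lemma on $\sigma_N$.

\section{Preliminaries}\label{sect-prelim}

For a symmetric matrix $W$ with eigenvalues $\lambda_0\le\lambda_1\le\cdots$, let $\sigma_k(W)$ be their $k$-th elementary symmetric function. We write $\sigma_k'(W)$ for its gradient, which is a matrix, and $\sigma_k''(W)[S,S]$ for its second derivative. Recall (see \cite{Re}) that $\sigma_k'(W)$ is a polynomial in $W$, that $\sigma_k'(W)e\cdot e=\sigma_{k-1}(W|_{e^\perp})$ for unit vectors $e$, and that the rows of $\sigma_k'(D^2f)$ are divergence free.

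Let $\Gamma$ be the closed G\aa rding cone of $\sigma_{N-1}$ among $N\times N$ matrices. It consists of the nonnegative matrices and of those with
\[
\lambda_0<0<\lambda_1,\qquad 1+\lambda_0\sum_{j=1}^{N-1}\frac1{\lambda_j}\ge0.
\]
It is a convex cone \cite{CNS}, $\sigma_{N-1}\ge0$ on it, and a matrix stays in it when its eigenvalues are increased. The function $\omega(W)=\lambda_0+\lambda_1$ is concave and nondecreasing. It is nonnegative on $\Gamma$ and, since $N\ge3$, positive on the invertible matrices of $\Gamma$.

Let $K$ be a convex solution and put $v=1-u$, $A=D^2v$. By a theorem of Lewis \cite{Le} (see also \cite{Ko}), $\nabla v\ne0$ in $\Omega\setminus K$, and for $0<t<1$ the set $\{v\le t\}$ is convex with positive principal curvatures. As $\tr A=0$, the matrix $A$ has one negative and $N-1$ positive eigenvalues in $\Omega\setminus K$. The body $K$ is strictly convex, because $\partial K$ is analytic. Since $|\nabla v|$ is constant on $\partial K$,
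\begin{equation}\label{Anu}
A\nu=-QH\nu\qquad\mbox{on }\partial K.
\end{equation}

For $0\le t<1$ let $h_t$ be the support function of $\{v\le t\}$, and let $h_1=h_\Omega$ be that of $\Omega$. For $|\theta|=1$ let $X(\theta,t)$ be the boundary point of $\{v\le t\}$ with outer normal $\theta$, and write $\nabla v(X)=p(\theta,t)\,\theta$. Differentiating this relation and $v(X)=t$ we get $AX_t=p_t\theta$ and
\[
\partial_th_t(\theta)=\theta\cdot X_t=\frac1p .
\]
Since $A^{-1}\theta\cdot\theta=\det(A|_{\theta^\perp})/\det A<0$, the function $p(\theta,\cdot)$ decreases strictly from $p(\theta,0)=Q$. Hence $|\nabla v|\le Q$, and $\nabla v$ is injective on $\Omega\setminus\inte K$. On its image we define the Legendre transform
\[
w(\nabla v(x))=x\cdot\nabla v(x)-v(x).
\]
We have $\nabla w=x$, so $w$ is $C^1$ up to the sphere $|\xi|=Q$. Moreover $D^2w=A^{-1}\in\Gamma$, and
\begin{equation}\label{hodo}
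\sigma_{N-1}(D^2w)=0\ \mbox{ for }|\xi|<Q,\qquad \xi\cdot\nabla w=w\ \mbox{ for }|\xi|=Q.
\end{equation}
We call the last equation, on any sphere centred at the origin, the \emph{Robin condition}.

\begin{lemma}\label{transplant}
Let $F$ be locally $C^{1,1}$ and $f=F\circ\nabla v$. Then
\begin{equation}\label{lap}
\Delta f=|\det A|\;\sigma_{N-1}'(D^2w):D^2F .
\end{equation}
In particular $w\circ\nabla v$ is harmonic, and $f$ is subharmonic if $D^2F\in\Gamma$. If $F$ is $C^1$ up to $|\xi|=Q$ and satisfies the Robin condition there, then $\partial_\nu f=-Hf$ on $\partial K$.
\end{lemma}

\begin{proof}
We have $\Delta f=A^2:D^2F$. From $\sigma_{N-1}(W)=\det W\,\tr W^{-1}$ and $\tr A=0$ we get $\sigma'_{N-1}(A^{-1})=A^2/|\det A|$, which gives \eqref{lap}. If $D^2F\in\Gamma$, then $\sigma_{N-1}(D^2w+sD^2F)$ is nonnegative for $s\ge0$ and vanishes at $s=0$, so $\Delta f\ge0$. The last statement follows from \eqref{Anu}.
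\end{proof}

\begin{lemma}\label{curvature}
The principal curvatures of $\partial K$ are positive. Consequently, $A$ is invertible on $\partial K$ and $w$ is smooth up to $|\xi|=Q$.
\end{lemma}

\begin{proof}
Fix $L>1$ with $LQ>\max H$, and let $g=1-Lv$ in the collar $\{0<v<1/(2L)\}$. Let $O_s$ be the rotation by a small angle $s$ in a fixed plane, and
\[
f=(w\circ O_s+w\circ O_{-s}-2w)\circ\nabla v.
\]
By Lemma \ref{transplant}, $f$ is subharmonic in the collar and $\partial_\nu f=-Hf$ on $\partial K$. Suppose that $m=\sup f/g$ is positive. Then $f-mg$ attains its maximum, zero, on the boundary of the collar. This cannot happen on $\partial K$, where we would have $\partial_\nu(f-mg)=m(LQ-H)>0$. On $\{v=1/(2L)\}$ we have $f\le Cs^2$, because $w$ is smooth near the image of this set. Hence $f\le Cs^2$ on $\partial K$ as well, that is,
\[
h_0(O_s\theta)+h_0(O_{-s}\theta)-2h_0(\theta)\le Cs^2\qquad\mbox{for }|\theta|=1.
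\]
This bound survives a translation of $K$, with another $C$. So assume that $0\in\partial K$, with normal $\theta$, and that the curvature vanishes there in a direction $e$. Then $h_0\ge0$ and $K$ contains points $re-o(r^2)\theta$. Taking $r=Ms$ gives $h_0(\theta\cos s+e\sin s)\ge(M-o(1))s^2$ for every $M$, a contradiction.
\end{proof}

Finally, we extend $w$ to the whole space. For $0<\tau\le1$ set
\[
w_\tau(\xi)=\min_{0\le t\le\tau}\big(h_t(\xi)-t\big),\qquad\xi\in\RR^N.
\]
These functions are uniformly Lipschitz, $h_0-1\le w_\tau\le h_0$, and $w_\tau\to w_1$ locally uniformly as $\tau\to1$. For $\tau<1$ and $\xi=r\theta$, the derivative $r/p-1$ of $h_t(\xi)-t$ is increasing in $t$, and therefore
\[
w_\tau(\xi)=\left\{\begin{array}{ll}
h_0(\xi), & r\ge Q,\\
w(\xi), & p(\theta,\tau)\le r\le Q,\\
h_\tau(\xi)-\tau,\quad & r\le p(\theta,\tau).
\end{array}\right.
\]
In all three regions $\nabla w_\tau=X(\theta,t)$, where $t$ is the minimizer. Thus $w_\tau$ is $C^1$ and piecewise smooth in $\RR^N\setminus\{0\}$, with Hessian in $\Gamma$. At an interface with normal $n$ the two one-sided Hessians differ by a multiple of $n\otimes n$, so they are ordered. Taking the smaller one, we find for every $\xi\ne0$ a matrix $W(\xi)\in\Gamma$ such that
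\begin{equation}\label{jet}
w_\tau(\xi+y)\ge w_\tau(\xi)+\nabla w_\tau(\xi)\cdot y+\tfrac12W(\xi)y\cdot y+o(|y|^2).
\end{equation}
At the origin $w_\tau$ has a convex conical point, and no smooth function touches it there from above.

\section{Non-degeneracy of solutions}\label{sect-nondeg}

Let $\N$ be the operator that sends a function on $\partial K$ to $-\partial_\nu$ of its harmonic extension vanishing on $\partial\Omega$. The numbers $\mu_k$ are the eigenvalues of $\N-H$, and $\mu_1$ has a positive eigenfunction $\varphi_1$. We first use a solution for another parameter as a barrier. The concavity behind this comparison goes back to Borell \cite{Bo}, and was applied to \eqref{P} in \cite{CT}.

\begin{proposition}\label{barrier}
Let $K$ and $\tilde K$ be convex solutions for $(\Omega,Q)$ and $(\tilde\Omega,\tilde Q)$, where $\tilde\Omega\subset\Omega$ is convex and $\tilde Q\le Q$.
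\begin{enumerate}[(i)]
\item If $\tilde Q<Q$, then $\mu_1(K)\ne0$.
\item If $\mu_1(K)>0$, then $\tilde K\subset K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde w_\tau$ be the functions associated with $\tilde K$, and put $f=(\tilde w_1-w)\circ\nabla v$. By Lemma \ref{transplant}, applied to $\tilde w_\tau$ with $\tau\to1$, $f$ is subharmonic and $\partial_\nu f=-Hf$ on $\partial K$. Since $\tilde w_1\le h_\Omega-1$, on $\{v=t\}$ we have $f\le(h_\Omega-h_t)(\nabla v)$. Hence $\limsup f\le0$ at $\partial\Omega$. So $f$ lies below the harmonic function that equals $f$ on $\partial K$ and $0$ on $\partial\Omega$, and
\begin{equation}\label{sub}
(\N-H)f\le0\qquad\mbox{on }\partial K.
\end{equation}

If $\tilde Q<Q$, then near $|\xi|=Q$ the function $\tilde w_1$ is the support function of $\tilde K$, whose Hessian is nonnegative and nonzero. Thus $\Delta f>0$ near $\partial K$, and \eqref{sub} is strict by Hopf's lemma. Multiplying by $\varphi_1$ gives $\mu_1\int_{\partial K}f\varphi_1<0$, which proves (i).

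Let $\mu_1>0$ and suppose that $m=\max_{\partial K}f/\varphi_1>0$. At a point where $m\varphi_1-f$ vanishes, the maximum principle gives $(\N-H)(m\varphi_1-f)\le0$. By \eqref{sub} this quantity is at least $m\mu_1\varphi_1>0$, a contradiction. So $f=Q(h_{\tilde K}-h_K)(\nu)\le0$ on $\partial K$, which is (ii).
\end{proof}

We turn to the second eigenvalue. After a dilation we may assume $Q=1$. Fix a ball with
\[
\overline{B_{4\delta}(\xi_0)}\subset\nabla v(\{0<v<1/2\}),
\]
and put $D=B_\delta(\xi_0)$ and $U=B_{2\delta}(\xi_0)\times(-\delta,\delta)$.

Let $\Gamma^*$ be the set of symmetric $(N+1)\times(N+1)$ matrices whose restriction to every hyperplane belongs to $\Gamma$. It is a closed convex cone, invariant under orthogonal maps, and its elements have nonnegative trace. By interlacing, $W\in\Gamma^*$ if and only if the $N$ smallest eigenvalues of $W$ are the eigenvalues of a matrix in $\Gamma$.

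Fix $\tau\in[1/2,1)$. For $\Xi=(\xi,\eta)\in\RR^N\times\RR$ define
\begin{equation}\label{ext}
\hw(\Xi)=\sup\Big\{\int w_\tau\,d\pi:\ \int y\,d\pi(y)=\xi,\ \ \int|y|^2\,d\pi(y)=|\Xi|^2\Big\},
\end{equation}
where $\pi$ runs over the probability measures on $\RR^N$. The constraints say that $\pi$ has mean $\xi$ and variance $\eta^2$. Equivalently, $\hw$ is the supremum of $\int w_\tau(\xi+\eta z)\,d\pi(z)$ over the measures with mean $0$ and variance $1$. So $\hw$ is Lipschitz, it is even in $\eta$, and $\hw(\xi,0)=w_\tau(\xi)$.

\begin{proposition}\label{extension}
The function $\hw$ has the following properties.
\begin{enumerate}[(i)]
\item It is homogeneous of degree one in $\{|\Xi|\ge1\}$.
\item $D^2\hw\in\Gamma^*$ in the sense of distributions.
\item $D^2\hw$ is bounded near every point $(\xi,0)$ with $\xi\neq0$.
\item $|D^2\hw|\le C_0$ and $\omega(D^2\hw)\ge c_0$ a.e.\ in $U$, with $C_0,c_0>0$ independent of $\tau$.
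\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: homogeneity.} Let $r=|\Xi|\ge1$ and let $\pi$ be admissible in \eqref{ext}. Move the mass at $y$ to $ry/|y|$ and multiply it by $|y|/r$. The total mass becomes at most one. We complete it to a probability measure $\tilde\pi$ with a multiple of the uniform measure on $\partial B_r$. Then $\tilde\pi$ is admissible. As $h_0$ is homogeneous and has positive mean on spheres,
\[
\int w_\tau\,d\pi\le\int h_0\,d\pi\le\int h_0\,d\tilde\pi=\int w_\tau\,d\tilde\pi.
\]
So $\hw(\Xi)$ is the supremum of $\int h_0\,d\pi$ over the probability measures on $\partial B_r$ with mean $\xi$. This gives (i).

\smallskip
\emph{Step 2: optimal measures.} Let $\eta\ne0$. The supremum in \eqref{ext} is a concave function of the moments $(\xi,|\Xi|^2)$, and we are at an interior point of its domain. A supporting affine function yields
\[
\widehat P(\xi',\eta')=\ell(\xi')+\tfrac\rho2(|\xi'|^2+\eta'^2),\qquad \widehat P\ge\hw,\qquad\widehat P(\Xi)=\hw(\Xi),
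\]
with $\ell$ affine. Put $P=\widehat P(\cdot,0)\ge w_\tau$. Since $w_\tau\ge h_0-1$, we have $\rho>0$, so $P-w_\tau$ grows quadratically. Along a maximizing sequence $\int(P-w_\tau)\,d\pi_n\to0$. Hence the second moments are uniformly integrable, and a subsequence converges to an admissible measure supported in $\{P=w_\tau\}$. By Carath\'eodory's theorem we may take this measure to be $\sum_im_i\delta_{y_i}$, with $m_i>0$ and with the points $(y_i,|y_i|^2)$ affinely independent. As $P$ touches $w_\tau$ from above at $y_i$, we have $y_i\ne0$ and
\[
S_i:=\rho I-W(y_i)\ge0.
\]

\smallskip
\emph{Step 3: varying the measure.} We claim that for $\Xi'=(\xi',\eta')$ near $\Xi$ there are admissible measures $\sum m_i'\delta_{y_i'}$ such that $m_i',y_i'$ depend smoothly on $\Xi'$, reduce to $m_i,y_i$ at $\Xi$, and the derivatives $M_i:\RR^{N+1}\to\RR^N$ of $y_i'$ at $\Xi$ have norm at most one. Let $L$ be the affine span of the $y_i$, and write $\xi'=y+q$ with $y\in L$ and $q\perp L$.

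If the $y_i$ are affinely dependent, then the points $(y_i,|y_i|^2)$ span $L\times\RR$. Choose $m_i'$ so that $\sum m_i'\delta_{y_i}$ has mean $y$ and variance $\eta'^2$, and put $y_i'=y_i+q$. Here $M_i$ is an orthogonal projection.

If the $y_i$ are affinely independent, they lie on a sphere in $L$, say $y_i=z+se_i$ with $z\in L$ and $|e_i|=1$. Put
\[
s'=\big(|y-z|^2+\eta'^2\big)^{1/2},\qquad y_i'=z+q+s'e_i,
\]
and define $m_i'$ by $\sum m_i'=1$ and $s'\sum m_i'e_i=y-z$. This measure has mean $\xi'$ and variance $s'^2-|y-z|^2=\eta'^2$, and $s'=s$ at $\Xi$. Also $\|M_i\|\le1$, because $e_i\perp q$ and $s'$ is a $1$-Lipschitz function of $(y,\eta')$. The claim is proved.

\smallskip
\emph{Step 4: proof of (ii).} Let a $C^2$ function $\Psi$ touch $\hw$ from above at $\Xi$. If $\eta\ne0$, Step 3 and \eqref{jet} give, for $\Xi'=\Xi+\Theta$,
\begin{align*}
\hw(\Xi')&\ge\widehat P(\Xi')-\sum_im_i'\,(P-w_\tau)(y_i')\\
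&\ge\widehat P(\Xi')-\frac12\sum_im_i\,S_iM_i\Theta\cdot M_i\Theta+o(|\Theta|^2).
\end{align*}
Therefore
\begin{equation}\label{lower}
D^2\Psi(\Xi)\ge\sum_im_i\big(\rho I-M_i^TS_iM_i\big).
\end{equation}
Since $S_i\ge0$ and $\|M_i\|\le1$, for $k\le N$ the $k$-th largest eigenvalue of $M_i^TS_iM_i$ is at most that of $S_i$. So the $N$ smallest eigenvalues of $\rho I-M_i^TS_iM_i$ dominate the eigenvalues of $W(y_i)\in\Gamma$. Each of these matrices thus belongs to $\Gamma^*$, and so does $D^2\Psi(\Xi)$.

If $\eta=0$, then $\xi\ne0$. Let $e$ be a unit eigenvector for the largest eigenvalue $\lambda$ of $W(\xi)$. From $2\hw(\xi',\eta')\ge w_\tau(\xi'+\eta'e)+w_\tau(\xi'-\eta'e)$ we get $D^2\Psi(\Xi)\ge\mathrm{diag}(W(\xi),\lambda)\in\Gamma^*$.

Hence $B:D^2\hw\ge0$ in the viscosity sense for every positive definite matrix $B$ in the dual cone of $\Gamma^*$. After a linear change of variables this says that $\hw$ is subharmonic, so the inequality also holds in distributions. Such matrices $B$ are dense in the dual cone, and (ii) follows.

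\smallskip
\emph{Step 5: proof of (iii) and (iv).} Let $\xi$ vary in a compact subset of $\RR^N\setminus\{0\}$. As $w_\tau$ is $C^{1,1}$ near this set and globally Lipschitz,
\[
w_\tau(\xi+y)\le w_\tau(\xi)+\nabla w_\tau(\xi)\cdot y+\tfrac C2|y|^2\qquad\mbox{for all }y\in\RR^N.
\]
On $B_{2\delta}(\xi_0)$ the constant does not depend on $\tau$. In the notation of Step 2,
\[
\tfrac\rho2\eta^2=\hw(\xi,\eta)-P(\xi)\le\hw(\xi,\eta)-w_\tau(\xi)\le\tfrac C2\eta^2.
\]
So locally $\hw$ is an infimum of paraboloids $\widehat P$ with $\rho\le C$, which gives $D^2\hw\le CI$. Since $\Delta\hw\ge0$, the Hessian is bounded.

Finally, let $\Xi\in U$ with $\eta\ne0$. By Chebyshev's inequality, the points $y_i$ that lie in $B_{4\delta}(\xi_0)$ carry mass at least $3/4$. By \eqref{lower} and the concavity of $\omega$,
\[
\omega(D^2\Psi(\Xi))\ge\sum_im_i\,\omega(W(y_i))\ge\frac34\inf_{B_{4\delta}(\xi_0)}\omega(D^2w)>0.
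\]
Applying this at the points where $\hw$ is twice differentiable gives (iv).
\end{proof}

The next lemma shows how the new variable is used. Let $\mathbf B_R$ be the ball of radius $R$ in $\RR^{N+1}$, let $\mathbf B_R^+$ be its part where $\eta>0$, and identify $B_R\subset\RR^N$ with its section $\eta=0$. Let $\mathcal T$ be the space of functions $\phi\in C^\infty(\RR^N)$ that vanish near the origin and are homogeneous of degree one for $|\xi|\ge1$.

\begin{lemma}\label{identity}
Let $R>1$, and let $f\in C^\infty(\overline{\mathbf B}_R)$ be even in $\eta$ and satisfy the Robin condition on $\partial\mathbf B_R$. Assume that $a=\sigma_{N-1}'(D^2f)$ is positive definite on $\overline{\mathbf B}_R$, and put $f_0=f(\cdot,0)$. Then there is a subspace of $\mathcal T$ of codimension at most one in which every $\phi$ has an extension $\Phi\in H^2(\mathbf B_R^+)$ with $a:D^2\Phi=0$ and
\begin{equation}\label{key}
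\int_{B_R}\phi\;\sigma_{N-1}'(D^2f_0):D^2\phi=\int_{\mathbf B_R^+}\eta\;\sigma_N''(D^2f)[D^2\Phi,D^2\Phi].
\end{equation}
\end{lemma}

\begin{proof}
If a smooth function satisfies the Robin condition, tangential differentiation shows that the normal $n=\Xi/R$ is an eigenvector of its Hessian on $\partial\mathbf B_R$.

We first check \eqref{key} for every smooth extension $\Phi$ of $\phi$ that satisfies the Robin condition. The symmetric matrix
\[
G=\frac{d}{ds}\Big|_{s=0}\sigma_N'(D^2f+sD^2\Phi)
\]
is divergence free and has $n$ as an eigenvector on $\partial\mathbf B_R$. The right-hand side of \eqref{key} equals
\[
\int_{\mathbf B_R^+}\eta\,G:D^2\Phi=\int_{\mathbf B_R^+}\mathrm{div}\,\big(\eta\,G\nabla\Phi-\Phi\,G\nabla\eta\big).
\]
The hemisphere does not contribute, because both $\Phi$ and $\eta$ satisfy the Robin condition. The flat part contributes $\int_{B_R}\phi\,G_{\eta\eta}$, and there $G_{\eta\eta}=\sigma_{N-1}'(D^2f_0):D^2\phi$. This is \eqref{key}.

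Now let $\mathcal L\chi=a:D^2\chi=\mathrm{div}(a\nabla\chi)$, defined on the functions in $H^2(\mathbf B_R)$ that satisfy the Robin condition. Since $an$ is parallel to $n$, this operator is self-adjoint with compact resolvent. It preserves the functions that are odd in $\eta$. An odd element of its kernel is smooth, so it has the form $\eta g$ with $g$ smooth. Then $\mathrm{div}(\eta^2a\nabla g)=0$ and $\partial_ng=0$, so $g$ is constant. Hence, for odd $k\in L^2$, the equation $\mathcal L\chi=k$ has an odd solution if and only if $\int k\eta=0$.

Let $\Phi_0(\xi,\eta)=\phi(\xi)\zeta(\eta/|\xi|)$, where $\zeta$ is a fixed even cut-off function with $\zeta(0)=1$. If its support is small enough, $\Phi_0$ is homogeneous near $\partial\mathbf B_R$. Under one linear condition on $\phi$ we can solve
\[
\mathcal L\chi=-\mathrm{sign}(\eta)\,a:D^2\Phi_0
\]
with $\chi$ odd, and we take $\Phi=\Phi_0+\chi$. Approximating the right-hand side in $L^2$ by smooth odd functions orthogonal to $\eta$, we see that $\chi$ is an $H^2$ limit of smooth odd functions that satisfy the Robin condition. So \eqref{key} holds for $\Phi$.
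\end{proof}

For a function $\phi$ on $D$, let $d(\phi)$ be its distance in $L^2(D)$ to the affine functions. If $\Phi\in H^2$ has trace $\phi$ on $\eta=0$, then
\begin{equation}\label{trace}
d(\phi)^2\le C\int_{D\times(0,\delta/2)}\eta\,|D^2\Phi|^2.
\end{equation}
Indeed, after subtracting an affine function, Poincar\'e's inequality bounds the squared $H^1$ norm of $\Phi$ on $D\times(\delta/4,\delta/2)$ by the right-hand side. It remains to square the formula $\phi=\Phi(\cdot,s)-s\Phi_\eta(\cdot,s)+\int_0^s\eta\,\Phi_{\eta\eta}\,d\eta$ and to average over $s\in(\delta/4,\delta/2)$.

\begin{proposition}\label{index}
There is $c>0$ such that every two-dimensional subspace of $\mathcal H$ contains a function $\varphi\ne0$ with
\[
\E(\varphi)\ge c\,d(\varphi\circ\nabla w)^2.
\]
\end{proposition}

\begin{proof}
Consider the functions $\varphi=\phi\circ\nabla v$, where $\phi\in\mathcal T$ vanishes near $\{r\theta:r\le p(\theta,\tau)\}$ for some $\tau\in[1/2,1)$. They are dense in $\mathcal H$. Indeed, by Lemma \ref{curvature} a smooth function that vanishes near $\partial\Omega$ has the form $\phi\circ\nabla v$ with $\phi\in C^\infty(\overline B_1)$. Joining $\phi$ to $|\xi|\phi(\xi/|\xi|)$ by a cut-off in a thin shell changes it little in $H^1$.

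It is therefore enough to treat a two-dimensional space $E$ of such functions $\phi$, with a constant $c$ that does not depend on $E$ or $\tau$. By Lemma \ref{transplant} and Green's formula,
\begin{equation}\label{Ehodo}
\E(\phi\circ\nabla v)=-\int_{\Omega\setminus K}\varphi\,\Delta\varphi\,dx=-\int_{B_1}\phi\;\sigma_{N-1}'(D^2w_\tau):D^2\phi\,d\xi.
\end{equation}

Fix $R>1$. To regularize $\hw$, let $F_\varepsilon$ be the average of the functions $s^{-1}\hw(sO\Xi)$ with respect to a smooth probability density on the group $(0,\infty)\times SO(N+1)$, supported within distance $\varepsilon$ of the identity. We also symmetrize it in $\eta$. This group acts transitively on $\RR^{N+1}\setminus\{0\}$, so $F_\varepsilon$ is smooth away from the origin. For small $\varepsilon$ it is homogeneous near $\partial\mathbf B_R$, and $D^2F_\varepsilon\in\Gamma^*$ in distributions.

Let $\zeta$ be a radial cut-off function supported in $\mathbf B_\varepsilon$ and equal to one near $0$, let $\tilde F_\varepsilon$ be the convolution of $F_\varepsilon$ with a radial mollifier, and put
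\[
f^\varepsilon=\zeta\tilde F_\varepsilon+(1-\zeta)F_\varepsilon+\tfrac\varepsilon2\big(R^2+|\Xi|^2\big).
\]
If the mollifier is concentrated enough, the terms of $D^2f^\varepsilon$ that contain derivatives of $\zeta$ have norm at most $\varepsilon/2$. Then $D^2f^\varepsilon-\frac\varepsilon2I\in\Gamma^*$. A matrix in $\Gamma^*$ has at most one negative eigenvalue, so $D^2f^\varepsilon$ takes values in
\[
\Gamma^*_+=\{W\in\Gamma^*:\ W\mbox{ has at least }N\mbox{ positive eigenvalues}\}.
\]
Moreover $f^\varepsilon$ is smooth, even in $\eta$, and satisfies the Robin condition on $\partial\mathbf B_R$. By Proposition \ref{extension}(iv), on $D\times(0,\delta/2)$ its Hessian lies for small $\varepsilon$ in
\[
\mathcal M=\{W\in\Gamma^*:\ |W|\le2C_0,\ \omega(W)\ge c_0/2\},
\]
which is a compact subset of $\Gamma_+^*$.

By Lemma A in the Appendix, for $W\in\Gamma_+^*$ the matrix $\sigma'_{N-1}(W)$ is positive definite, and $\sigma_N''(W)$ is negative definite on $\{S:\sigma_{N-1}'(W):S=0\}$. The latter holds uniformly for $W\in\mathcal M$. Hence Lemma \ref{identity} and \eqref{trace} give a unit vector $\phi\in E$ such that
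\[
-\int_{B_R}\phi\;\sigma_{N-1}'(D^2f^\varepsilon_0):D^2\phi\ \ge\ c\,d(\phi)^2,
\]
where $c>0$ depends only on $N$, $\delta$, $C_0$ and $c_0$.

As $\varepsilon\to0$, $f_0^\varepsilon\to w_\tau$ uniformly on $B_R$. By Proposition \ref{extension}(iii) the Hessians stay bounded away from the origin. The entries of $\sigma'_{N-1}$ are linear combinations of minors, which are weakly-$*$ continuous along such sequences \cite{Ba}. As $E$ has finite dimension, the last inequality holds with $w_\tau$ in place of $f_0^\varepsilon$, for some unit vector $\phi\in E$. Letting $R\to1$ and using \eqref{Ehodo} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Teo1}]
Part (2) is Proposition \ref{barrier}(i) with $\tilde\Omega=\Omega$.

To prove (1), suppose that $\mu_2\le0$. Then $\E\le0$ on the span of the first two eigenfunctions of \eqref{lin}. By Proposition \ref{index}, this span contains some $\varphi\ne0$ such that $\varphi\circ\nabla w$ is affine in $D$. Thus
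\[
\varphi=e\cdot\nabla v+b,\qquad e\in\RR^N,\ b\in\RR,
\]
in an open set, and hence in all of $\Omega\setminus K$, both sides being harmonic. By the maximum principle $|\varphi|\le Cu$, so $\varphi\to0$ at $\partial\Omega$. The function $e\cdot\nabla v$ vanishes somewhere on each level set of $v$. Therefore $b=0$ and $e\ne0$.

Slide a small ball inside $\Omega$ in the direction $e$ until it touches $\partial\Omega$, at a point $x_0$. The outer normal to the ball at $x_0$ has positive scalar product with $e$, so Hopf's lemma gives $u(x_0-se)\ge cs$ for small $s>0$. But
\[
u(x_0-se)=\int_0^s\varphi(x_0-te)\,dt=o(s),
\]
a contradiction.
\end{proof}

\section{Multiplicity of solutions}\label{sect-multi}

We now let $\Omega$ vary, with the Hausdorff distance $d_H$. To count solutions we need compactness and local uniqueness.

\begin{lemma}\label{compact}
Let $K_n$ be convex solutions for $(\Omega_n,Q_n)$, where the bounded open convex sets $\Omega_n$ converge to $\Omega$ and $Q_n\to Q\in(0,\infty)$. Then a subsequence of $\partial K_n$ converges in $C^{2,\alpha}$ to the boundary of a convex solution for $(\Omega,Q)$.
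\end{lemma}

\begin{proof}
We have $|\nabla v_n|\le Q_n$. Along a subsequence, $v_n\to v$ uniformly and $K_n\to K$, a nonempty compact convex subset of $\Omega$. The function $v$ is Lipschitz, vanishes on $K$, equals $1$ on $\partial\Omega$, and is harmonic and positive in $\Omega\setminus K$.

Suppose that $K$ has empty interior. Placing the origin at an exposed point of $K$, we may assume that $K\setminus\{0\}\subset\{x_N=0,\ x_1<0\}$. Let $(r,\vartheta)$ be polar coordinates in the $(x_1,x_N)$-plane, and let $V$ be the closed wedge $|\vartheta|\le3\pi/4$. Then $V\cap K=\{0\}$, so $v$ has a positive minimum on $V\cap\partial B_s$ for small $s$. The maximum principle gives $v\ge c\,r^{2/3}\cos(2\vartheta/3)$ in $V\cap B_s$, which is impossible for a Lipschitz function with $v(0)=0$.

So $K$ has interior points, $\partial K$ is locally a Lipschitz graph, and $\partial K_n\to\partial K$. Passing to the limit at touching points of test functions, we see that $|\nabla v|=Q$ on $\partial K$ in the viscosity sense. We use two results on viscosity solutions of the one-phase problem \cite[Theorems 1.1 and 1.2]{DS}. First, a Lipschitz free boundary is $C^{1,\gamma}$. Second, there is a universal $\bar\varepsilon>0$ such that, for $Q=1$, the inequalities $(x_N-\bar\varepsilon)^+\le v\le(x_N+\bar\varepsilon)^+$ in a unit ball centred on the free boundary imply that the free boundary is $C^{1,\gamma}$ in the half-size ball, with universal bounds. Bounds of every order then follow from the partial hodograph transform and Schauder estimates, as in \cite{KN}.

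By the first result $K$ is a smooth convex solution. Hence, at a small fixed scale, $v/Q$ is $\bar\varepsilon/2$-flat at all points of $\partial K$, and $v_n/Q_n$ is $\bar\varepsilon$-flat at all points of $\partial K_n$ for large $n$. The second result gives the convergence in $C^{2,\alpha}$.
\end{proof}

\begin{lemma}\label{IFT}
Let $K$ be a convex solution for $(\Omega,Q)$ with $\mu_1(K)\ne0$. Then $\partial K$ has a $C^{2,\alpha}$ neighbourhood that contains exactly one solution for each $(\Omega',Q')$ close to $(\Omega,Q)$, with $\Omega'$ convex. This solution is convex and depends continuously on $(\Omega',Q')$.
\end{lemma}

\begin{proof}
For small $\rho\in C^{2,\alpha}(\partial K)$, let $K_\rho$ be the body bounded by $\{x+\rho(x)\nu(x)\}$. It is convex by Lemma \ref{curvature}. Let $u_{\rho,\Omega'}$ be its potential in $\Omega'$, and set
\[
\mathcal F(\rho,\Omega')(x)=|\nabla u_{\rho,\Omega'}|\big(x+\rho(x)\nu(x)\big),\qquad \mathcal F(\rho,\Omega')\in C^{1,\alpha}(\partial K).
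\]
Pull the equation back to $\Omega'\setminus K$ by a diffeomorphism that depends affinely on $\rho$ and is the identity outside a collar of $\partial K$. The Lax--Milgram theorem and local Schauder estimates show that $\mathcal F$ is $C^2$ in $\rho$, with bounds uniform in $\Omega'$.

Affine barriers show that the potentials are bounded by a fixed multiple of the distance to the outer boundary. So $|u_{\rho,\Omega'}-u_{\rho,\Omega''}|\le C\,d_H(\Omega',\Omega'')$. This difference is harmonic near $\partial K_\rho$ and vanishes on it, so $\mathcal F$ is Lipschitz in $\Omega'$. By interpolation, $D_\rho\mathcal F$ is continuous in $(\rho,\Omega')$.

At $(0,\Omega)$ the derivative of the potential in the direction $\rho$ is the harmonic function equal to $Q\rho$ on $\partial K$ and to $0$ on $\partial\Omega$. With \eqref{Anu} this gives
\[
D_\rho\mathcal F(0,\Omega)=Q(\N-H).
\]
The operator $\N$ is an isomorphism from $C^{2,\alpha}(\partial K)$ onto $C^{1,\alpha}(\partial K)$, and multiplication by $H$ is compact between these spaces. The kernel of $\N-H$ is trivial, since $\mu_1\ne0$ and, by Theorem \ref{Teo1}, $\mu_2>0$. So the implicit function theorem applies to the equation $\mathcal F(\rho,\Omega')=Q'$.
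\end{proof}

\begin{proof}[Proof of Theorem \ref{Teo2}]
Let $Q>Q^*$. Fix a ball $B\subset\Omega$ and a number $\bar Q>Q$ that is larger than the critical value in \eqref{ball} for $B$. Join $(\Omega,Q)$ to $(B,\bar Q)$ by the path
\[
(\Omega,Q'),\quad Q\le Q'\le\bar Q,\qquad\mbox{followed by}\qquad\big((1-s)\Omega+sB,\ \bar Q\big),\quad0\le s\le1.
\]
By Proposition \ref{barrier}(i), every convex solution along this path has $\mu_1\ne0$. On the first part the barrier is a convex solution in $\Omega$ with parameter less than $Q$. On the second it is a radial solution in $B$ with parameter less than $\bar Q$.

By Lemmas \ref{compact} and \ref{IFT}, the number of convex solutions is finite and locally constant along the path, and the solutions form continuous branches. On each branch $\mu_1$ is continuous, so it keeps its sign.

At the end point $(B,\bar Q)$, the connected group of rotations of $B$ acts on the finite set of convex solutions, so it fixes each of them. They are therefore the two concentric balls given by \eqref{ball}, one with $\mu_1>0$ and one with $\mu_1<0$. Hence for $(\Omega,Q)$ there are exactly two convex solutions $K_Q^\pm$, with $\pm\mu_1(K_Q^\pm)>0$. They are continuous in $Q$ by Lemma \ref{IFT}, and $\mu_2(K_Q^-)>0$ by Theorem \ref{Teo1}.

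Finally, Proposition \ref{barrier}(ii) gives $K_Q^-\subset K_Q^+$. If the boundaries touched, Hopf's lemma would show that the two potentials have different normal derivatives at the touching point, whereas both equal $-Q$.
\end{proof}

\section*{Appendix}

We prove the algebraic fact used in Proposition \ref{index}. In the open G\aa rding cone of $\sigma_N$ it is classical. The point is that here $\sigma_N(W)$ may be negative.

\begin{lemmaA}
Let $W\in\Gamma^*$ have at least $N$ positive eigenvalues. Then $\sigma_{N-1}'(W)$ is positive definite, and $\sigma_N''(W)[S,S]<0$ for every symmetric matrix $S\ne0$ with $\sigma_{N-1}'(W):S=0$.
\end{lemmaA}

\begin{proof}
Let $W=\mathrm{diag}(\lambda_0,\dots,\lambda_N)$, with $\lambda_0\le\dots\le\lambda_N$ and $\lambda_1>0$. Put
\[
a_j=\frac1{\lambda_j}\ \ (1\le j\le N),\qquad\alpha=\sum_{j=1}^Na_j,\qquad\beta=\alpha-a_N,\qquad\Pi=\lambda_1\cdots\lambda_N.
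\]
The hypothesis $W\in\Gamma^*$ means that $\lambda_0\ge-1/\beta$. We have
\[
\sigma_N''(W)[S,S]=\sum_{i\ne j}c_{ij}\big(S_{ii}S_{jj}-S_{ij}^2\big),
\]
where $c_{ij}$ is $\sigma_{N-2}$ of the eigenvalues other than $\lambda_i$ and $\lambda_j$. Explicitly, for $i,j\ge1$,
\[
c_{0j}=\Pi\,a_j(\alpha-a_j),\qquad c_{ij}=\Pi\,a_ia_j\big(1+\lambda_0(\alpha-a_i-a_j)\big).
\]
These numbers are positive, since $0\le\alpha-a_i-a_j<\beta$. The matrix $\sigma_{N-1}'(W)$ is diagonal with entries $\frac12\sum_{j\ne i}c_{ij}$. Hence it is positive definite, and
\[
\sigma_N''(W)[I,S]=2\,\sigma_{N-1}'(W):S,\qquad\sigma_N''(W)[I,I]>0.
\]
So it suffices to show that $\sigma_N''(W)$ is nondegenerate and has exactly one positive direction. It is negative definite on the off-diagonal entries. We are left with the form $q(s)=\sum_{i\ne j}c_{ij}s_is_j$ on $\RR^{N+1}$.

Write $b_j=a_js_j$ for $j\ge1$ and $b=\sum b_j$, and consider the $(N-1)$-dimensional space
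\[
V=\Big\{s:\ s_0=0,\ \sum_{j=1}^N(\alpha-a_j)b_j=0\Big\}.
\]
On $V$ we have $\sum a_jb_j=\alpha b$, and a direct expansion gives
\[
\frac{q(s)}\Pi=\Big(b^2-\sum b_j^2\Big)+\lambda_0\Big(-\alpha b^2-\sum(\alpha-2a_j)b_j^2\Big).
\]
Up to the factor $\Pi$, the second bracket is the second derivative of $\sigma_{N-1}(\lambda_1,\dots,\lambda_N)$ in a direction in which its first derivative vanishes. It is nonpositive, because $\sigma_{N-1}^{1/(N-1)}$ is concave on the positive orthant. So we may replace $\lambda_0$ by $-1/\beta$, and we obtain
\[
\frac{\beta\,q(s)}\Pi\le(2\alpha-a_N)\,b^2-\sum(2a_j-a_N)b_j^2.
\]
The weights $2a_j-a_N$ are positive, their sum is $2\alpha-Na_N$, and $\sum(2a_j-a_N)b_j=(2\alpha-a_N)b$ on $V$. By the Cauchy--Schwarz inequality,
\[
(2\alpha-a_N)\,b^2\le\frac{2\alpha-Na_N}{2\alpha-a_N}\sum(2a_j-a_N)b_j^2.
\]
The fraction is less than one, so $q$ is negative definite on $V$.

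The $q$-orthogonal complement of $V$ is a plane that contains $e_0=(1,0,\dots,0)$. We have $q(e_0)=0$, and $e_0$ is not in the kernel of $q$ because $c_{0j}>0$. So on this plane $q$ has one positive and one negative direction, and the proof is complete.
\end{proof}

\end{document}
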